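\documentclass[11pt]{article}

\title{Output-Sensitive Convex Hulls in Almost Linear Time\\ in Every Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb,xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RoofHull}{\textsc{RoofHull}\xspace}
\newcommand{\Lower}{\textsc{Lower}\xspace}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\inter}{int}

\begin{document}

\maketitle

\begin{abstract}
  We give a deterministic algorithm that computes the convex hull of $n$ points in $\R^d$ in $O(n\log^{O(1)} n + f^{1+\eps})$ time on the real RAM, for any constants $d$ and $\eps>0$.
  Here $f$ is the number of facets of the hull, counted after triangulation if the hull is not simplicial.
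  The bound does not depend on the spread or the precision of the input.
  Almost linear running times were previously known only for $d\le 5$.
  In higher dimensions, the exponent of the best known bound tended to $2$, even for hulls of linear size.
  The algorithm also yields a data structure of size $O(f^{1+\eps})$ that answers exact membership and extreme point queries in polylogarithmic time.
  The main idea is to divide and conquer without ever subdividing a face that merely passes through a subproblem.
  Such faces are represented implicitly by the convex hull of the subproblem's boundary and are recovered on demand by parametric search.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

  Constructing the convex hull of a finite point set is one of the oldest problems in computational geometry.
  Halfspace intersections, Voronoi diagrams, and power diagrams all reduce to it.
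  For $n$ points in $\R^d$, with $d$ constant, the worst case is settled at $\Theta(n\log n+n^{\lfloor d/2\rfloor})$ time~\cite{chazelle93,clarkson89}.
  However, the number $f$ of facets may be anywhere from a constant to $\Theta(n^{\lfloor d/2\rfloor})$, and one would like to pay only for the facets that are present.
  In terms of $n$ and $f$, the known lower bound is $\Omega(n\log f+f)$~\cite{kirkpatrick86}.
  How closely it can be approached is Problem~15 on the list of Mitchell and O'Rourke~\cite{mitchell01}.

  In low dimensions the answer is known up to logarithmic factors.
  There are $O(n\log f)$-time algorithms for $d\le 3$~\cite{kirkpatrick86,clarkson89,chan96optimal}.
  Chan, Snoeyink, and Yap achieved $O((n+f)\log^2 f)$ for $d=4$~\cite{chan97}, and Amato and Ramos achieved $O((n+f)\log^3 f)$ for $d=5$~\cite{amato96}.

  For $d\ge 6$, a polynomial gap has remained, even for points in general position.
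  Gift-wrapping takes $O(nf)$ time~\cite{swart85}.
  Seidel's shelling algorithm takes $O(n^2+f\log n)$ time~\cite{seidel86}, and Matou\v{s}ek reduced the first term to $n^{2-2/(\lfloor d/2\rfloor+1)}\log^{O(1)}n$~\cite{matousek93linear}.
  Chan obtained $O(n\log f+(nf)^{1-1/(\lfloor d/2\rfloor+1)}\log^{O(1)}n)$~\cite{chan96output}.
  The method of Chan, Snoeyink, and Yap gives
  \[
    O\bigl((n+(nf)^{1-1/\lceil d/2\rceil}+fn^{1-2/\lceil d/2\rceil})\log^{O(1)}n\bigr).
  \]
  When $f=\Theta(n)$, the best of these bounds is roughly $n^{2-2/\lceil d/2\rceil}$.
  This is $n^{4/3}$ in $\R^6$ and $n^{3/2}$ in $\R^7$, and it approaches $n^2$ as the dimension grows.

  Miller and Sheehy avoided this gap in a special case~\cite{miller14}.
  Using mesh generation, they built Voronoi diagrams in any fixed dimension in $O(f\log n\log\Delta)$ time, where $\Delta$ is the spread of the input.
  They asked whether a more combinatorial method could remove the dependence on the spread, and whether a comparable bound holds for general convex hulls.

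  In this paper, we show that both can be done at once, at the price of a factor $f^\eps$ in place of the logarithms.
  We work with the dual problem of computing the upper envelope of $n$ affine functions, and we subdivide its domain recursively into convex cells.
  The standard difficulty is that one face of the envelope can cross many cells, so the subproblems together are much larger than the output.
  But a face with no vertex inside a cell is, within that cell, the convex hull of its intersection with the cell's boundary.
  Once we can solve linear programs over the boundary, we can therefore optimize over all such faces without listing them.
  The convex hull of the boundary forms a \emph{roof} over the envelope, and only the vertices strictly beneath the roof remain to be found.
  We charge the work in a cell to those vertices.
  The problem of finding the vertices beneath a given roof keeps its form when it is restricted to a hyperplane, and this permits an induction on the dimension.

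  \paragraph{Contribution}
    We present the \RoofHull algorithm.
    For any constants $d$ and $\eps>0$, it computes the convex hull of $n$ points in $\R^d$ deterministically in
    \[
      O(n\log^{c}n+f^{1+\eps})
    \]
    time, where $c$ depends only on $d$ and $\eps$ (Theorem~\ref{thm:main}).
    Thus the exponent of the convex hull problem, as a function of $n+f$, is $1$ in every fixed dimension.
    The coordinates may be arbitrary real numbers.
    Degenerate inputs are allowed, in which case the output is a standard triangulation of the boundary and $f$ is its size.

    The same construction gives a data structure of size $O(f^{1+\eps})$ for exact membership and extreme point queries with polylogarithmic query time (Theorem~\ref{thm:queries}).
    Both results carry over to power diagrams.
    In particular, exact nearest neighbor queries can be answered in polylogarithmic time with space almost linear in the actual size of the Voronoi diagram (Corollary~\ref{cor:power}).

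    We do not reach polylogarithmic time per facet, and the constant $c$ is large.
    The earlier algorithms remain faster for $d\le 5$, for very small or very large $f$, and for constructing Voronoi diagrams of polynomial spread.

  \paragraph{Related Work}
    The closest algorithms are the divide, prune, and conquer methods of Edelsbrunner and Shi~\cite{edelsbrunner91}, Chan, Snoeyink, and Yap~\cite{chan97}, and Amato and Ramos~\cite{amato96}.
    From them we take the plan of solving the problem on the boundary of a cell, in one dimension less, and using the solution to prune the input to the interior.
    They construct the boundary solutions explicitly, whereas we construct only the part that lies beneath a roof.
    Separating the objects that end in a cell from those that pass through it is familiar from hereditary segment trees~\cite{chazelle94}.

    Our subroutines are classical.
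    Pairing functions and discarding one of each resolved pair is the pruning step of Megiddo~\cite{megiddo84} and of Kirkpatrick and Seidel~\cite{kirkpatrick86}.
    Locating an optimum by solving on a hyperplane and inspecting the tight constraints also comes from~\cite{megiddo84}.
    We restrict roofs to flats by parametric search~\cite{megiddo79}, nested as in the work of Cohen and Megiddo~\cite{cohen93} and of Norton, Plotkin, and Tardos~\cite{norton92}.
    As in Seidel's algorithm~\cite{seidel86}, linear programming finds a first contact for each input point, and the other contacts are discovered from neighboring faces.

    The hull of a subset of the input can be far more complex than the hull of the whole input.
    This is the source of the lower bounds for incremental algorithms~\cite{avis97,bremner99}.
    It does not affect our algorithm, because every vertex reported by a subproblem lies on the final envelope.

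    For queries on a polytope, the general data structures use about $n^{\lfloor d/2\rfloor}$ space to get logarithmic query time, or about $n^{1-1/\lfloor d/2\rfloor}$ query time with near-linear space~\cite{clarkson88,matousek93linear,matousek93ray}.
    Space near-linear in $f$ with polylogarithmic query time is known for $3$-polytopes~\cite{dobkin90} and for point location in three-dimensional convex subdivisions~\cite{preparata92}.

\section{Background}
\label{sec:background}

  \paragraph{Model and Notation}
    We use the real RAM with the four arithmetic operations and comparisons.
    The dimension $d\ge2$ and the parameter $\eps>0$ are constants, and $m:=d-1$.
    The notation $\Ot(\cdot)$ hides a factor $\log^{O(1)}n$ whose exponent may depend on these constants.
    The interior $\inter\sigma$ and boundary $\partial\sigma$ of a polytope $\sigma$ are always taken relative to its affine hull $\aff\sigma$.

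  \paragraph{Hulls and Their Size}
    Let $P=\{p_1,\dots,p_n\}\subset\R^d$ be numbered in lexicographic order.
    We assume that $P$ affinely spans $\R^d$, since otherwise we can work in its affine hull.
    The \textbf{pulling triangulation} of a face of $\conv P$ is defined recursively, by joining its first vertex to the pulling triangulations of those of its facets that do not contain that vertex.
    Throughout, $f$ is the number of $(d-1)$-simplices in the pulling triangulations of the facets of $\conv P$.
    To \textbf{compute the hull} is to list these simplices.
    Grouping them by hyperplane gives the facets and their vertices.

    If the hull is simplicial, as it is for points in general position, then $f$ is the number of facets, and the total number of faces is $\Theta(f)$.
    In general, $f$ is at most the number of maximal chains of faces.

  \paragraph{Perturbation}
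    Suppose that the origin is interior to $\conv P$, and let $P^\eta$ consist of the points $p_i^\eta:=p_i/(1-\eta^i)$.
    This is the usual lexicographic perturbation of the polar inequalities $p_i\cdot y\le 1$.
    For all sufficiently small $\eta>0$, it has two standard properties.
    \begin{itemize}
      \item[(P1)] The points of $P^\eta$ on any supporting hyperplane of $\conv P^\eta$ are linearly independent. In particular, there are at most $d$ of them.
      \item[(P2)] The facets of $\conv P^\eta$, as sets of indices, are the $f$ simplices of the pulling triangulation.
    \end{itemize}
    For (P1), a dependence $\sum c_ip_i=0$ among such points would force the nonzero polynomial $\sum c_i(1-\eta^i)$ to vanish.
    For (P2), each facet of $\conv P$ breaks into the regular subdivision with heights $-\eta^i$, which is its pulling triangulation (see~\cite[Sec.~4.3]{deloera10}).

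  \paragraph{Envelopes and Cells}
    Let $H$ be a family of $n$ affine functions on $\R^m$ and let $Q\subset\R^m$ be a box.
    The \textbf{envelope} of $H$ is the convex function $F(x):=\max_{\ell\in H}\ell(x)$.
    The \textbf{tight set} of a point is
    \[
      A(x):=\{\ell\in H:\ell(x)=F(x)\}.
    \]
    We always assume that $|A(x)|\le d$ for all $x\in Q$.

    A \textbf{cell} is a nonempty convex polytope in $Q$, of any dimension, with $O(\log n)$ facets.
    A cell has $\Ot(1)$ faces, and they can be listed by brute force in $\Ot(1)$ time.
    The epigraph of $F$ over a cell $\sigma$ is a convex polyhedron.
    The projections of its vertices and bounded edges are the \textbf{vertices} and \textbf{edges of $F$ on $\sigma$}.
    For nonempty $S\subseteq H$, the \textbf{region} of $S$ is
    \[
      R_\sigma(S):=\{x\in\sigma: S\subseteq A(x)\}.
    \]
    A nonempty region is the projection of a bounded face of the epigraph, so its vertices and edges are vertices and edges of $F$ on $\sigma$.
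    The following facts come from describing faces by their tight constraints.
    \begin{itemize}
      \item[(E1)] Let $\varphi$ be the smallest face of $\sigma$ that contains $x$.
        Then $x$ is a vertex of $F$ on $\sigma$ if and only if it is the only point of $\aff\varphi$ at which all functions of $A(x)$ agree.
        So a vertex is determined by $\varphi$ and $A(x)$.
      \item[(E2)] Let $\rho\subseteq\sigma$ be a cell and let $x\in\rho$.
        If $x$ is a vertex of $F$ on $\sigma$, then it is a vertex of $F$ on $\rho$.
        The converse holds if $\rho$ is a facet of $\sigma$, or if $\dim\rho=\dim\sigma$ and $x\in\inter\rho$.
      \item[(E3)] A vertex or edge $e$ of $F$ on $\sigma$ that meets $\inter\sigma$ is itself a region.
        Namely, $e=R_\sigma(S_e)$, where $S_e$ is the tight set of any point of $\inter e$.
    \end{itemize}

  \paragraph{Nets}
    We use the deterministic construction of nets in the following form~\cite{matousek95,chazelle96}.
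    Let $\gamma>0$ be a constant.
    From a multiset of hyperplanes in a space of constant dimension, one can select $O(1)$ hyperplanes in linear time with the following property.
    If no selected hyperplane strictly separates two points, then at most a $\gamma$ fraction of all the hyperplanes do.
    The algorithm examines the hyperplanes only through the combinatorial types of arrangements of subsets of them.

\section{Algorithm}
\label{sec:algorithm}

  The \RoofHull algorithm first turns the hull problem into $2d$ envelope problems.
  It solves each of them with a recursive procedure called \Lower, and then it reads the facets off the vertices of the envelopes.
  We begin with the objects that \Lower manipulates.
  All proofs are in Section~\ref{sec:analysis}.

  \subsection{Roofs and Oracles}
  \label{sub:roofs}

    A \textbf{roof} on a polytope $\sigma\subseteq Q$ is a convex, piecewise linear function $G:\sigma\to\R$ with $G\ge F$.
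    Its \textbf{contact set} is
    \[
      Z(G):=\{x\in\sigma:G(x)=F(x)\}.
    \]
    The \textbf{hidden vertices} of $G$ are the vertices of $F$ on $\sigma$ that are not in $Z(G)$.
    A nonempty set $S\subseteq H$ is \textbf{needed} for $G$ if
    \[
      R_\sigma(S)\not\subseteq Z(G), \quad\text{and either } |S|=1 \text{ or } R_\sigma(S)\cap Z(G)\ne\emptyset.
    \]
    So the needed sets name the functions that appear beneath the roof and the regions that lead there from the contact set.

    If $\dim\sigma\ge1$, the \textbf{tightening} of $G$ is the function $\widehat G$ on $\sigma$ whose epigraph is the convex hull of the epigraphs of $G$ and of $F|_{\partial\sigma}$.

    Roofs are never stored explicitly.
    An \textbf{oracle} for $G$ is a deterministic procedure that, for any \textbf{slope} $g\in\R^m$, returns
    \begin{itemize}
      \item a point $x\in\sigma$ that minimizes $G(x)-g\cdot x$, with the value $G(x)$, and
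      \item a \textbf{label}, which is a set of at most $d$ functions of $H$ that includes every $\ell\in H$ with $\ell(x)=G(x)$.
    \end{itemize}
    The procedure cannot read $g$.
    It may only make \textbf{sign tests}, each of which reveals the sign of $a\cdot g+\beta$ for a vector $a$ and a number $\beta$ of its choice.
    Its \textbf{cost} is its maximum number of steps.
    An oracle for $F|_\sigma$ is called an \textbf{exact oracle} for $\sigma$.

    There are four primitives, which are implemented in Lemmas~\ref{lem:restrict}--\ref{lem:cut}.
    \begin{description}
      \item[Restrict.] From an oracle for a roof $G$ on $\sigma$, make an oracle for $G|_\rho$, where $\rho\subseteq\sigma$ is any cell.
      \item[Tighten.] From an oracle for a roof $G$ on a cell and exact oracles for the facets of that cell, make an oracle for $\widehat G$.
      \item[Locate.] Let $\tau\subseteq\sigma$ be cells of the same positive dimension.
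        Using exact oracles for the facets of $\tau$, decide whether the minimizer of $F(x)-g\cdot x$ over $\sigma$ lies in $\inter\tau$.
        Ties may be broken in favor of either the lexicographically largest or the smallest minimizer.
      \item[Cut.] Given a cell $\tau$ and a set $W\subseteq H$ having $w\ge2$ distinct restrictions to $\tau$, subdivide $\tau$ into at most $b$ pieces of the same dimension, where $b\ge 2$ depends only on $d$.
        For each piece, return a set of \textbf{survivors} from $W$.
        The survivors have at most $5w/6$ distinct restrictions and include every function of $W$ that is tight somewhere in the interior of the piece.
    \end{description}

  \subsection{Preprocessing}
  \label{sub:preprocessing}

    Sort $P$, translate the centroid of $d+1$ affinely independent points to the origin, and replace $P$ by $P^\eta$, treating $\eta$ as a symbolic infinitesimal.
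    Identify each of the $2d$ facets of the cube $[-1,1]^d$, in turn, with the box $Q=[-1,1]^m$.
    Let $H$ consist of the restrictions of the functions $y\mapsto p_i^\eta\cdot y$ to that facet.
    By (P1), tight sets have at most $d$ elements.

    The initial roof is the constant $1+\max_Q F$, found by evaluating $F$ at the corners of $Q$.
    Its oracle returns the best corner and an empty label.
    Its contact set is empty, so every vertex is hidden and only singletons are needed.
    We call \Lower on $Q$ with this roof and the list of all $n$ singletons.

  \subsection{Lowering the roof}
  \label{sub:lowering}

    The input to $\Lower(\sigma,G,\LL)$ is a cell $\sigma$, an oracle for a roof $G$ on $\sigma$, and a list $\LL$ of nonempty subsets of $H$, each of size at most $d$.
    The input is \textbf{valid} if $\LL$ contains every set needed for $G$.
    The procedure reports the hidden vertices of $G$ with their tight sets, and it returns an exact oracle for $\sigma$.

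    If $\sigma$ is a single point $x$, we query the oracle once and evaluate at $x$ all the functions that occur in the label or in $\LL$.
    The largest of them give $F(x)$ and $A(x)$.
    We report $x$ if $F(x)<G(x)$.
    The exact oracle returns the stored triple $(x,F(x),A(x))$.

    Otherwise, we grow a tree of cells with root $\sigma$, in which the children of a node subdivide it.
    Each node $\tau$ gets a roof $G_\tau$, a list $\LL_\tau$, a set $W_\tau\subseteq H$ of candidates, and some tokens.
    A \textbf{token} is a pair $(S,+)$ or $(S,-)$ with $S\subseteq H$ nonempty.
    Its \textbf{target} is, respectively, the lexicographically largest or smallest minimizer over $\sigma$ of
    \[
      F(x)-\frac1{|S|}\sum_{\ell\in S}\ell(x).
    \]
    If $R_\sigma(S)$ is nonempty, then it is exactly the set of minimizers.
    In particular, if $R_\sigma(S)$ is an edge, then the targets of the two tokens of $S$ are its endpoints.

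    Fix a constant $\delta>0$ and set
    \[
      s:=\lceil(\delta/m)\log_b n\rceil.
    \]
    A node is an \textbf{anchor} if its depth is a multiple of $s$.
    The root has depth $0$.
    For uniformity, we give the root a dummy parent that has roof $G$ and list $\LL$ and holds both tokens of every set in $\LL$.
    All functions occurring in $\LL$ count as survivors for the root.
    A node $\tau$ with parent $\pi$ is processed in four steps.
    \begin{enumerate}
      \item For each facet $\rho$ of $\tau$, call $\Lower(\rho,G_\pi|_\rho,\LL_\pi)$.
      \item If $\tau$ is an anchor, let $G_\tau$ be the tightening of $G_\pi|_\tau$.
        Otherwise, let $G_\tau:=G_\pi|_\tau$.
      \item Using Locate, pass to $\tau$ the tokens of $\pi$ whose targets lie in $\inter\tau$.
        For each vertex $y$ reported in Step~1 and each nonempty $S\subseteq A(y)$, create both tokens of $S$ at $\tau$.
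        Let $\LL_\tau$ consist of all nonempty subsets of the sets of the tokens now at $\tau$.
      \item Let $W_\tau$ be the set of survivors for $\tau$ that occur in $\LL_\tau$.
        If $W_\tau$ has at most one distinct restriction to $\tau$, then $\tau$ is a leaf.
        Otherwise, apply Cut to $\tau$ and $W_\tau$, and process the pieces as the children of $\tau$.
    \end{enumerate}
    No oracle is built in Step~2 unless $\tau$ is an anchor.
    The roof of any other node is a restriction of the roof of its nearest anchor ancestor, and we always apply Restrict directly to the oracle of that anchor.

    When the tree is complete, we collect the points reported by all the calls made in Step~1.
    We remove duplicates and report those that are vertices of $F$ on $\sigma$, which we test using (E1).

    The exact oracle for $\sigma$ searches the tree.
    Starting at the dummy parent, it uses Locate to move repeatedly to the child whose interior contains the minimizer.
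    If the current node has children but none qualifies, it returns the best answer among the exact oracles of their facets.
    If it reaches a leaf $\tau$, it returns the answer of an oracle for $\widehat{G_\tau}$.

  \subsection{Postprocessing}
  \label{sub:postprocessing}

    Among the vertices reported by the $2d$ top-level calls, we keep those whose tight sets have $d$ elements.
    The output is the list of these tight sets with duplicates removed.

\section{Analysis}
\label{sec:analysis}

\subsection{The Primitives}
\label{sub:primitives}

  An oracle has only finitely many possible executions, because its cost is finite and it learns about $g$ only through sign tests.
  It can be run at the slope $g\pm(\xi,\xi^2,\dots,\xi^m)$ for infinitesimal $\xi>0$ with constant overhead: when $a\cdot g+\beta=0$, the first nonzero coordinate of $a$ decides the test.
  This execution agrees with the real one for all small $\xi$.
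  Its answer is therefore the lexicographically largest or smallest minimizer for $g$.
  For small $\xi$, the perturbed slope also avoids any given finite union of hyperplanes.
  So, when we design an oracle or implement Locate, we may assume that $g$ is \textbf{generic}, meaning that each of the finitely many minimization problems involved has a unique solution.
  Note also that comparing $z-g\cdot x$ for two known pairs $(x,z)$ takes one sign test.

  \begin{lemma}[Restrict]\label{lem:restrict}
    If a roof $G$ on $\sigma$ has an oracle of cost $T$, then for any cell $\rho\subseteq\sigma$, the roof $G|_\rho$ has an oracle of cost $(T\log n)^{O(1)}$.
  \end{lemma}
  \begin{proof}
    We first restrict to a single hyperplane $\nu\cdot x=t$ that meets $\sigma$.
    Let $x(\lambda)$ be the answer of the given oracle at slope $g+\lambda\nu$.
    This is a step function of $\lambda$ with finitely many steps.
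    Adding the optimality inequalities at $\lambda$ and $\lambda'$ gives
    \[
      (\lambda'-\lambda)\bigl(\nu\cdot x(\lambda')-\nu\cdot x(\lambda)\bigr)\ge0.
    \]
    So $\nu\cdot x(\lambda)$ is nondecreasing.
    It runs from $\min_\sigma\nu\cdot x$ at $\lambda=-\infty$ to $\max_\sigma\nu\cdot x$ at $\lambda=+\infty$.
    Any minimizer for a slope $g+\lambda\nu$ that lies on the hyperplane solves the restricted problem, since $\lambda\nu\cdot x$ is constant there.
    In particular, if $\nu\cdot x(-\infty)=t$, we return the answer at $-\infty$.

    Otherwise, $\lambda^*:=\sup\{\lambda:\nu\cdot x(\lambda)<t\}$ is finite.
    The one-sided limits $x^-:=x(\lambda^*-)$ and $x^+:=x(\lambda^*+)$ satisfy
    \[
      \nu\cdot x^-<t\le\nu\cdot x^+.
    \]
    By continuity, both are minimizers at slope $g+\lambda^*\nu$.
    Hence $G$ is affine on the segment between them, and every point of that segment is a minimizer.
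    We return the point $x$ of the segment with $\nu\cdot x=t$, the interpolated value, and the label of $x^+$.
    To see that this label is correct, suppose that $\ell(x)=G(x)$.
    The function $G-\ell$ is affine and nonnegative on the segment, and it vanishes at $x\ne x^-$.
    So it vanishes at $x^+$.

    To find $x^\pm$, we simulate the oracle at $\lambda^*\pm$ without knowing $\lambda^*$.
    Consider a test $a\cdot(g+\lambda\nu)+\beta$.
    If $a\cdot\nu=0$, it is a sign test on $g$.
    Otherwise, it has a root $\lambda_0$ that is a known affine function of $g$, and its outcome is determined by comparing $\lambda_0$ with $\lambda^*$.
    We have
    \[
      \lambda_0<\lambda^*\iff\nu\cdot x(\lambda_0+)<t,
      \qquad
      \lambda_0>\lambda^*\iff\nu\cdot x(\lambda_0-)\ge t.
    \]
    So the comparison takes two further runs of the oracle.
    Every test in those runs is a sign test on $g$, because $g+\lambda_0\nu$ is affine in $g$, and ties are broken by the coefficient of $\lambda$.
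    The run at $-\infty$ is simulated by looking at the coefficient of $\lambda$ first.
    The total cost is $O(T^2)$.

    Now consider the cell $\rho$.
    For each nonempty face $\varphi$ of $\rho$, including $\rho$ itself, at most $m$ hyperplane restrictions give an oracle for $G$ on $\sigma\cap\aff\varphi$ of cost $O(T^{2^m})$.
    We query all of these and return the best answer that lies in $\rho$.
    The minimizer over $\rho$ lies in $\inter\varphi$ for some $\varphi$.
    By convexity it is a minimizer over $\sigma\cap\aff\varphi$, and for generic $g$ it is the only one.
    So it is among the answers.
  \end{proof}

  \begin{lemma}[Tighten]\label{lem:tighten}
    Let $G$ be a roof on a cell $\sigma$ of positive dimension.
    \begin{itemize}
      \item[(a)] $\widehat G$ is a roof, $\widehat G\le G$, and $\partial\sigma\subseteq Z(\widehat G)$.
      \item[(b)] A region that is contained in $\inter\sigma$ and is disjoint from $Z(G)$ is also disjoint from $Z(\widehat G)$.
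      \item[(c)] An oracle for $G$ and exact oracles for the facets of $\sigma$, all of cost at most $T$, give an oracle for $\widehat G$ of cost $O(T\log n)$.
    \end{itemize}
  \end{lemma}
  \begin{proof}
    Part (a) holds because the epigraph of $F|_\sigma$ is convex and contains the sets whose hull is taken.

    For (b), let $R_\sigma(S)\subseteq\inter\sigma$ contain a point $x\in Z(\widehat G)$.
    Write $(x,F(x))$ as a convex combination, with positive weights, of points $(y_i,z_i)$ from the epigraphs of $G$ and $F|_{\partial\sigma}$.
    For each $\ell\in S$ we have $z_i\ge F(y_i)\ge\ell(y_i)$, and both ends average to $F(x)$.
    So equality holds throughout, and each $y_i$ lies in $R_\sigma(S)$.
    Then $y_i\notin\partial\sigma$, and therefore $F(y_i)=z_i\ge G(y_i)$.
    Thus the region meets $Z(G)$.

    For (c), return the best of the answers of the given oracles, with its label.
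    This pair $(x,z)$ minimizes $z-g\cdot x$ over the epigraph of $\widehat G$.
    So $z=\widehat G(x)$, and the label remains correct.
  \end{proof}

  \begin{lemma}[Locate]\label{lem:locate}
    If the exact oracles for the facets of $\tau$ have cost at most $T$, then Locate takes $\Ot(T)$ steps and accesses $g$ only by sign tests.
  \end{lemma}
  \begin{proof}
    Let $g$ be generic, let $\Phi(x):=F(x)-g\cdot x$, and let $x^*$ minimize $\Phi$ over $\sigma$.
    The facet oracles give a minimizer $y$ of $\Phi$ over $\partial\tau$ and a label $\Lambda\supseteq A(y)$.
    Put $\Psi(x):=\max_{\ell\in\Lambda}\ell(x)-g\cdot x$.
    Then $\Psi\le\Phi$, with equality in a neighborhood of $y$.
    We claim that
    \[
      x^*\in\inter\tau\iff\min_\tau\Psi<\Phi(y).
    \]
    If $x^*\in\inter\tau$, then $\Psi(x^*)\le\Phi(x^*)<\Phi(y)$.
    Conversely, suppose that $\Psi(z)<\Phi(y)$ for some $z\in\tau$.
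    By convexity, the points $x\neq y$ of the segment $yz$ close to $y$ satisfy $\Phi(x)=\Psi(x)<\Phi(y)$.
    So the minimum of $\Phi$ over $\tau$ is attained in $\inter\tau$.
    That point is a local minimizer over $\sigma$, and hence it is $x^*$.

    The condition on the right is checked with one sign test for each of the $\Ot(1)$ vertices of the envelope of $\Lambda$ on $\tau$.
  \end{proof}

  \begin{lemma}[Cut]\label{lem:cut}
    Cut can be performed in $\Ot(|W|)$ time so that each piece is the intersection of $\tau$ with a simplex.
  \end{lemma}
  \begin{proof}
    Sort $W$ into $w$ classes according to their restrictions to $\aff\tau$, and form $\lfloor w/2\rfloor$ disjoint pairs of classes.
    The \emph{bisector} of a pair is the subset of $\aff\tau$ where the two restrictions agree.
    It is a hyperplane of $\aff\tau$ or is empty.
    Compute a net for the nonempty bisectors with $\gamma=1/(2d^2)$.
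    Triangulate the arrangement of the net inside $Q\cap\aff\tau$ without adding vertices.
    This gives $O(1)$ simplices, and the pieces are their full-dimensional intersections with $\tau$.

    A bisector that meets the interior of a simplex strictly separates two of its at most $d$ vertices.
    No hyperplane of the net does this, so at most half of the pairs have such a bisector.
    In each remaining pair, one class is strictly below the other throughout the interior of the simplex, and we discard it.
    This discards at least $\lfloor w/2\rfloor/2\ge w/6$ classes.
  \end{proof}

  It follows that every tree has depth $O(\log n)$.
  Each cut adds at most $d$ facets to a node, and the calls to \Lower pass through at most $m$ positive dimensions.
  So all nodes and their facets are indeed cells.

\subsection{Correctness}
\label{sub:correctness}

  The first lemma says that the part of the envelope beneath a roof is controlled by the hidden vertices, no matter how complex the contact set may be.

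  \begin{lemma}[Hidden Vertices]\label{lem:hidden}
    Let $G$ be a roof on a cell $\sigma$ with $k$ hidden vertices, and let $\rho\subseteq\sigma$ be a cell.
    \begin{itemize}
      \item[(a)] Every region not contained in $Z(G)$ has a hidden vertex. In particular, if $k=0$, then $G=F|_\sigma$.
      \item[(b)] The roof $G|_\rho$ has $\Ot(k)$ hidden vertices.
      \item[(c)] Every set needed for $G|_\rho$ is needed for $G$.
    \end{itemize}
  \end{lemma}
  \begin{proof}
    On a region, $F$ is affine, so $G-F$ is convex and nonnegative.
    If it vanishes at the vertices of the region, then it vanishes on the whole region.
    Since the regions cover $\sigma$, this proves (a).

    Let $y$ be a hidden vertex of $G|_\rho$.
    The region $R_\sigma(A(y))$ contains $y\notin Z(G)$.
    By (a), it contains a hidden vertex $u$ of $G$, and so $A(y)\subseteq A(u)$.
    Thus there are at most $2^dk$ possibilities for $A(y)$.
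    By (E1), $y$ is determined by $A(y)$ and one of the $\Ot(1)$ faces of $\rho$.
    This proves (b).

    Part (c) follows from $R_\rho(S)=R_\sigma(S)\cap\rho$ and $Z(G|_\rho)=Z(G)\cap\rho$.
  \end{proof}

  Now fix a call $\Lower(\sigma,G,\LL)$ with valid input and $\dim\sigma\ge1$.
  Along a path of the tree, the interiors of the nodes are nested and the roofs only decrease.
  Applying Lemma~\ref{lem:tighten}(b) at each anchor on the path to a node $\tau$ shows that, for every region $R$ of $\sigma$,
  \begin{equation}\label{eq:persist}
    R\subseteq\inter\tau \ \text{ and }\ R\cap Z(G)=\emptyset
    \quad\Longrightarrow\quad R\cap Z(G_\tau)=\emptyset.
  \end{equation}
  Let $U_\tau$ be the set of hidden vertices of $G$ that lie in $\inter\tau$.
  By (E2), (E3), and \eqref{eq:persist}, $U_\tau$ is also the set of hidden vertices of $G_\tau$ that lie in $\inter\tau$.

  A region may be needed in many nodes of the same depth, while each token goes to only one of them.
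  The next lemma shows that the other nodes learn of the region through one of its edges.

  \begin{lemma}[Tokens Suffice]\label{lem:tokens}
    Suppose that \Lower is correct on valid inputs of dimension less than $\dim\sigma$.
    Then, for every node $\tau$, the calls in Step~1 have valid input, and $\LL_\tau$ contains every set needed for $G_\tau$.
  \end{lemma}
  \begin{proof}
    We use induction down the tree.
    Let $\pi$ be the parent of $\tau$.
    The list $\LL_\pi$ contains the sets needed for $G_\pi$, so the calls in Step~1 are valid by Lemma~\ref{lem:hidden}(c).
    Observe that if a token is held by an ancestor of $\tau$, possibly the dummy, and its target is in $\inter\tau$, then it reaches $\tau$.

    Let $S$ be needed for $G_\tau$.
    We must find a token at $\tau$ whose set contains $S$.
    By Lemma~\ref{lem:hidden}(a), $R_\tau(S)$ has a vertex $u$ that is hidden for $G_\tau$.
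    If $u\in\partial\tau$, then $u$ is a vertex of $F$ on a facet of $\tau$, and $F(u)<G_\tau(u)\le G_\pi(u)$.
    So $u$ is reported in Step~1, and the tokens of $S\subseteq A(u)$ are created at $\tau$.
    We may therefore assume that $u\in U_\tau$.
    Then $u$ is a vertex of $R:=R_\sigma(S)$.

    \emph{Case 1: $R\subseteq\inter\tau$.}
    The region $R$ contains $u\notin Z(G)$.
    If $|S|>1$, then $R$ meets $Z(G_\tau)$, so it meets $Z(G)$ by~\eqref{eq:persist}.
    Hence $S$ is needed for $G$, and the dummy holds its tokens.
    Their targets lie in $R\subseteq\inter\tau$, so they reach $\tau$.

    \emph{Case 2: $R\not\subseteq\inter\tau$.}
    Now $R$ has a vertex in $U_\tau$ and a vertex outside $U_\tau$.
    The graph of a polytope is connected, so $R$ has an edge $e=vv'$ with $v\in U_\tau$ and $v'\notin U_\tau$.
    By (E3), $e=R_\sigma(S_e)$, and $S\subseteq S_e$.
    One of the two tokens of $S_e$ has target $v\in\inter\tau$.
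    So it is enough to show that both tokens of $S_e$ are present at $\tau$ or at one of its ancestors.

    If $e$ meets $Z(G)$, then $S_e$ is needed for $G$, because $v\notin Z(G)$.
    In this case the dummy holds the tokens.

    Otherwise, $v'$ is a hidden vertex of $G$, and so $v'\notin\inter\tau$.
    Let $\tau'$ be the first node on the path from the root to $\tau$ with $e\not\subseteq\inter\tau'$, and let $\pi'$ be its parent.
    The region $R_{\tau'}(S_e)=e\cap\tau'$ is a segment from $v$ to a point $y\in\partial\tau'$.
    So $y$ is a vertex of $F$ on $\tau'$, and hence on a facet of $\tau'$.
    Moreover, $e$ is disjoint from $Z(G_{\pi'})$.
    This is immediate if $\pi'$ is the dummy, and otherwise it follows from $e\subseteq\inter\pi'$ and~\eqref{eq:persist}.
    Thus $y$ is reported in Step~1 at $\tau'$.
    Since $S_e\subseteq A(y)$, the tokens of $S_e$ are created at $\tau'$.
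  \end{proof}

  \begin{lemma}[Correctness]\label{lem:correct}
    On valid input, $\Lower(\sigma,G,\LL)$ reports exactly the hidden vertices of $G$, with their tight sets, and returns an exact oracle for $\sigma$.
  \end{lemma}
  \begin{proof}
    We use induction on $\dim\sigma$.
    Suppose that $\sigma=\{x\}$.
    If $F(x)=G(x)$, then $A(x)$ is contained in the label.
    If $F(x)<G(x)$, then $\{\ell\}$ is needed for every $\ell\in A(x)$.
    Either way, all the tight functions are evaluated, and the output is correct.

    Now let $\dim\sigma\ge1$.
    We claim that $A(u)\subseteq W_\tau$ for every node $\tau$ and every $u\in U_\tau$.
    Indeed, for $\ell\in A(u)$, the set $\{\ell\}$ is needed for $G$ and for the roof of each node on the path to $\tau$.
    By Lemma~\ref{lem:tokens}, $\ell$ occurs in all the lists on this path.
    It also survives every cut on the path, because it is tight at the interior point $u$.
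    This proves the claim.

    By (E1), the functions of $A(u)$ do not all agree on $\tau$.
    So $U_\tau$ is empty for every leaf $\tau$.
    By Lemma~\ref{lem:tighten}(a), the roof $\widehat{G_\tau}$ of a leaf then has no hidden vertices, and by Lemma~\ref{lem:hidden}(a) it equals $F|_\tau$.
    The tree search is therefore correct when it ends at a leaf.
    When it ends elsewhere, the minimizer lies in some child but in the interior of none, so it lies on one of the facets that are queried.

    Every point reported in Step~1 satisfies $F<G_\pi\le G$, so every point in the output is a hidden vertex of $G$.
    Conversely, let $u$ be a hidden vertex of $G$.
    If $u\in\partial\sigma$, it is reported in Step~1 at the root.
    Otherwise, let $\tau$ be the deepest node with $u\in U_\tau$.
    This node is not a leaf, so $u$ lies on a facet $\rho$ of one of its children.
    By (E2), $u$ is a vertex of $F$ on $\rho$, and $u\notin Z(G_\tau)$.
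    So the call on $\rho$ reports it.
  \end{proof}

\subsection{Running time analysis}
\label{sub:time}

  \begin{theorem}[Running Time]\label{thm:main}
    For every $d\ge2$ and $\eps>0$, there is a constant $c$ such that \RoofHull, with a suitable choice of $\delta$, computes the hull of any $n$ points in $\R^d$ deterministically in $O(n\log^c n+f^{1+\eps})$ time.
  \end{theorem}

  The spacing $s$ of the anchors balances two costs.
  Between consecutive anchors, the faces around one hidden vertex can be cut many times, and this increases the size of the subproblems.
  At each anchor, the oracles are nested more deeply, and this increases the cost of a query.
  We bound the two effects in turn.
  Let $B:=b^s=O(n^{\delta/m})$.

  \paragraph{Counting Subproblems}
    Tightening removes all the hidden vertices on the boundary of an anchor.
    So the artificial vertices created by cutting do not accumulate from one anchor to the next.

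  \begin{lemma}[Subproblem Bound]\label{lem:count}
    Consider a valid call $\Lower(\sigma,G,\LL)$ with $\dim\sigma\ge1$ in which $G$ has $k$ hidden vertices.
    Put $N:=1+|\LL|$.
    The calls it makes in Step~1 have $\Ot(Bk)$ hidden vertices in total.
    Their number and the total length of their lists are $\Ot(N+Bk)$.
    Outside these calls, it performs $\Ot(N+Bk)$ oracle queries and other steps.
  \end{lemma}
  \begin{proof}
    For an anchor $\alpha$, the roof $G_\alpha$ has no hidden vertices on $\partial\alpha$, so its set of hidden vertices is exactly $U_\alpha$.
    Nodes of the same depth have disjoint interiors.
    Hence $\sum_\alpha|U_\alpha|=\Ot(k)$.

    Let $\tau$ be a node other than the root, and let $\alpha$ be the nearest anchor among its proper ancestors.
    The $O(\log n)$ calls made at $\tau$ use restrictions of $G_\alpha$.
    By Lemma~\ref{lem:hidden}(b), they have $\Ot(|U_\alpha|)$ hidden vertices.
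    At most $b+\dots+b^s\le2B$ nodes share the same $\alpha$.
    The calls made at the root have $\Ot(k)$ hidden vertices.
    The total is $\Ot(Bk)$.

    Each reported vertex creates $O(1)$ tokens, so there are $\Ot(N+Bk)$ tokens in all.
    A token is passed to at most one child, so it visits $O(\log n)$ nodes.
    If $t_\tau$ is the number of tokens at $\tau$, it follows that
    \[
      \sum_\tau t_\tau=\Ot(N+Bk).
    \]
    A node without tokens is a leaf, so the same bound holds for the number of nodes.
    Both $|\LL_\tau|$ and $|W_\tau|$ are $O(t_\tau)$.
    Each list is handed to $O(\log n)$ calls, and each token at a node is tested against at most $b$ children.
    An oracle is built by recording a cell and pointers to other oracles or to the tree.
    The bound on the work now follows from Lemmas~\ref{lem:locate} and~\ref{lem:cut}, with all set operations done by sorting.
  \end{proof}

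  \paragraph{Counting Oracle Levels}
    The oracle for the initial constant roof and the exact oracles for single points have \textbf{level} $0$.
    Every other oracle is made by Restrict, by Tighten, or by a tree search.
    Its level is one more than the largest level of the oracles from which it is made.

  \begin{lemma}[Oracle Bound]\label{lem:levels}
    Every oracle built by the algorithm has level $O(1)$ and cost $\Ot(1)$.
  \end{lemma}
  \begin{proof}
    A path in any of the trees contains at most $J=O(1+(\log n)/s)=O(1+1/\delta)$ anchors.
    Let $h_j$ be the largest amount by which the level of an oracle built during a call of dimension $j$ can exceed the level of the input oracle of that call.
    Then $h_0=0$.

    Let $j\ge1$, and suppose that the roof of the dummy or of an anchor has level $h$.
    Consider the nodes below it, down to and including the next anchors.
    The restrictions used at these nodes are made directly from that roof, so they have level $h+1$.
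    The oracles built during their facet calls have level at most $h+1+h_{j-1}$.
    The tightened roofs, at the next anchors and at leaves, have level at most $h+2+h_{j-1}$.
    This increase occurs at most $J+1$ times along a path, and the tree search adds one more level.
    So
    \[
      h_j\le(J+1)(h_{j-1}+2)+1,
    \]
    and $h_m=O(J^m)=O(1)$.

    By Lemmas~\ref{lem:restrict}--\ref{lem:locate}, each of the three constructions turns oracles of cost at most $T$ into one of cost at most $(T\log n)^C$, where $C$ depends only on $d$.
    After a constant number of levels, the cost is still $\log^{O(1)}n$.
  \end{proof}

  \begin{lemma}[Envelope Bound]\label{lem:envelope}
    Let $H$ be a family of $n$ affine functions on a box $Q\subset\R^m$ with tight sets of size at most $d$, and suppose that $F$ has $k$ vertices on $Q$.
    For any constant $\delta>0$, one can list these vertices with their tight sets, and build an exact oracle for $Q$ of cost $\Ot(1)$, in $\Ot(n+kn^\delta)$ time.
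  \end{lemma}
  \begin{proof}
    Call \Lower with the constant roof and the list of singletons.
    The output is correct by Lemma~\ref{lem:correct}.
    Over all the calls of dimension $j$, let $K_j$ be the total number of hidden vertices and let $N_j$ be the sum of $1+|\LL|$.
    Then $K_m=k$ and $N_m=n+1$, and Lemma~\ref{lem:count} gives
    \[
      K_{j-1}=\Ot(BK_j),\qquad N_{j-1}=\Ot(N_j+BK_j).
    \]
    So $K_j=\Ot(B^{m-j}k)$ and $N_j=\Ot(n+B^{m-j}k)$.
    The calls of dimension $j\ge1$ perform $\Ot(N_j+BK_j)$ queries and other steps, and the calls of dimension $0$ perform $\Ot(N_0)$.
    By Lemma~\ref{lem:levels}, each query takes $\Ot(1)$ time.
    The total is $\Ot(n+B^mk)=\Ot(n+kn^\delta)$.
  \end{proof}

  To apply this bound to the perturbed points, we must check that symbolic arithmetic is cheap.

  \begin{lemma}[Bounded Expressions]\label{lem:expressions}
    Every number in the computation that is derived arithmetically from the coordinates is the value of an expression of constant size in those coordinates.
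    Consequently, the execution on $P^\eta$, for all sufficiently small $\eta>0$, can be simulated with constant overhead.
  \end{lemma}
  \begin{proof}
    Represent each cell by its defining equations and inequalities.
    A hyperplane introduced by Cut is spanned by vertices of an arrangement in $Q\cap\aff\tau$.
    So it is determined by $O(1)$ bisectors, the facets of $Q$, and the equations of $\aff\tau$.
    It does not depend arithmetically on earlier cuts in the same tree.
    The equations of $\aff\tau$ are at most $m$ hyperplanes, which come from $Q$ or from trees of higher dimension.
    By downward induction on the dimension, all these hyperplanes have expressions of constant size.
    So do the vertices of cells, the affine hulls of their faces, and the vertices of envelopes on them.
    The net construction needs only the signs of determinants of constant size.

    The value of the initial roof and the slope of a token each involve $O(1)$ functions.
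    Every answer and every test coefficient of an oracle is computed in $O(1)$ operations from the quantities above and from answers and test coefficients of oracles of lower level.
    The first claim now follows from Lemma~\ref{lem:levels}.

    On input $P^\eta$, each such number is a ratio of two polynomials in $\eta$ that have $O(1)$ terms and exponents $O(n)$.
    We store the polynomials sparsely and read signs from their lowest-order nonzero terms, as is usual in symbolic perturbation~\cite{edelsbrunner90}.
    Any finite number of these comparisons agree with the real ones for all small $\eta$, and the length of the real execution is bounded independently of $\eta$.
  \end{proof}

  \paragraph{The main result.}
    It remains to translate the bound for envelopes into one for hulls.

  \begin{proof}[Proof of Theorem~\ref{thm:main}]
    By (P1) and (P2), every tight set on the boundary of the cube is the vertex set of a face of the simplicial polytope $\conv P^\eta$, which has $f$ facets.
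    So there are at most $2^df$ different tight sets.
    By (E1), each of the $2d$ envelopes has $O(f)$ vertices.

    A tight set of size $d$ spans a facet of $\conv P^\eta$.
    Conversely, the outer normal ray of a facet meets the boundary of the cube in a point whose tight set is that facet.
    These $d$ functions agree only on the normal line, so the point is a vertex by (E1).
    Thus the postprocessing lists exactly the facets of $\conv P^\eta$, which by (P2) is the required output.

    By Lemmas~\ref{lem:envelope} and~\ref{lem:expressions}, the running time is
    \[
      \Ot(n+fn^\delta)=O(n\log^cn+fn^{2\delta}).
    \]
    Choose $\delta$ so that $1/(1-2\delta)=1+\eps$.
    If $f\le n^{1-2\delta}$, then $fn^{2\delta}\le n$.
    Otherwise $n<f^{1+\eps}$, and $fn^{2\delta}\le f^{1+2\delta(1+\eps)}=f^{1+\eps}$.
  \end{proof}

\subsection{Queries and power diagrams}
\label{sub:queries}

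  The exact oracles outlive the construction and can be used as a search structure.

  \begin{theorem}[Queries]\label{thm:queries}
    Within the time bound of Theorem~\ref{thm:main}, one can build a data structure of size $O(f^{1+\eps})$ that answers each of the following queries in $\log^{O(1)}f$ time: decide whether a point $q$ lies in $\conv P$, and find a point of $P$ that maximizes a linear function.
  \end{theorem}
  \begin{proof}
    Compute the hull and discard all points that are not vertices.
    At most $df$ points remain, and their pulling triangulation is unchanged.
    Run the algorithm again on these points and keep the $2d$ exact oracles.
    The second run takes $O(f^{1+\eps})$ time and hence $O(f^{1+\eps})$ space, and its oracles have cost $\log^{O(1)}f$.

    The polytopes $\conv P^\eta$ contain $\conv P$ and converge to it.
    So $q\in\conv P$ if and only if, for all small $\eta$, we have $\max_i p_i^\eta\cdot y-q\cdot y\ge0$ for all $y$ on the boundary of the cube.
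    This is decided by one query to each oracle.

    To maximize $p\cdot y$ for a given $y\ne0$, scale $y$ to lie on a facet of the cube and use Lemma~\ref{lem:restrict} to restrict the oracle of that facet to the cell $\{y\}$.
    The label contains a point that is optimal for all small $\eta$, and hence for $\eta=0$.
    We return the best point in the label.
  \end{proof}

  Sites $s_i\in\R^m$ with real weights $\omega_i$ lift to the points $p_i=(s_i,\|s_i\|^2-\omega_i)\in\R^d$.
  We say that they are in general position if no $d$ sites lie on a hyperplane of $\R^m$ and no $d+1$ lifted points lie on a hyperplane of $\R^d$.

  \begin{corollary}[Power Diagrams]\label{cor:power}
    Suppose that the power diagram of $n\ge d$ weighted sites in general position in $\R^m$ has $f$ faces.
    It can be constructed in $O(n\log^{O(1)}n+f^{1+\eps})$ time, together with a data structure of size $O(f^{1+\eps})$ that finds a site minimizing $\|q-s_i\|^2-\omega_i$ for any query $q$ in $\log^{O(1)}f$ time.
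  \end{corollary}
  \begin{proof}
    Apply Lemma~\ref{lem:envelope} to the functions $y\mapsto p_i\cdot y$ on each facet of the box $[-1,1]^m\times[-1,0]$ other than the top one.
    These facets represent all the directions whose last coordinate is at most $0$.
    By general position, every tight set is a simplex of the weighted Delaunay triangulation, which is dual to the power diagram.
    So the envelopes have $O(f)$ vertices, and the tight sets of size $d$ are exactly the full-dimensional simplices.
    The other faces and their incidences are obtained by sorting.
    The best site for a query $q$ is the one that maximizes $p_i\cdot(2q,-1)$.
    After discarding the sites that appear in no simplex, we proceed as in Theorem~\ref{thm:queries}.
  \end{proof}

\section{Conclusion}
\label{sec:conclusion}

  In every fixed dimension, convex hulls can be built in time almost linear in the size of the input and output, and they can be searched in polylogarithmic time with almost linear space.
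  The algorithm combines divide and conquer with an implicit representation of the faces that cross a subproblem.

  The factor $f^\eps$ has a single source.
  If every node were an anchor, Lemma~\ref{lem:count} would bound the work by $(n+f)\log^{O(1)}n$ oracle queries and other steps.
  However, the oracles would then be nested too deeply to be evaluated quickly.
  A way to maintain a roof under $O(\log n)$ rounds of restriction and tightening in each dimension, with polylogarithmic query cost, would give polylogarithmic time per facet.
  Whether $O(n\log f+f)$ is attainable remains open for all $d\ge4$.

  For degenerate inputs, our bound is in terms of a triangulation of the boundary.
  It would be interesting to know whether the number of faces of the hull itself can take its place.

\begin{thebibliography}{99}

\bibitem{amato96}
N.~M. Amato and E.~A. Ramos.
On computing Voronoi diagrams by divide-prune-and-conquer.
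In \emph{Proc. 12th Symposium on Computational Geometry}, pages 166--175, 1996.

\bibitem{avis97}
D.~Avis, D.~Bremner, and R.~Seidel.
How good are convex hull algorithms?
\emph{Comput. Geom.}, 7:265--301, 1997.

\bibitem{bremner99}
D.~Bremner.
Incremental convex hull algorithms are not output sensitive.
\emph{Discrete Comput. Geom.}, 21:57--68, 1999.

\bibitem{chan96optimal}
T.~M. Chan.
Optimal output-sensitive convex hull algorithms in two and three dimensions.
\emph{Discrete Comput. Geom.}, 16:361--368, 1996.

\bibitem{chan96output}
T.~M. Chan.
Output-sensitive results on convex hulls, extreme points, and related problems.
\emph{Discrete Comput. Geom.}, 16:369--387, 1996.

\bibitem{chan97}
T.~M. Chan, J.~Snoeyink, and C.-K. Yap.
Primal dividing and dual pruning: Output-sensitive construction of four-dimensional polytopes and three-dimensional Voronoi diagrams.
\emph{Discrete Comput. Geom.}, 18:433--454, 1997.

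\bibitem{chazelle93}
B.~Chazelle.
An optimal convex hull algorithm in any fixed dimension.
\emph{Discrete Comput. Geom.}, 10:377--409, 1993.

\bibitem{chazelle94}
B.~Chazelle, H.~Edelsbrunner, L.~J. Guibas, and M.~Sharir.
Algorithms for bichromatic line-segment problems and polyhedral terrains.
\emph{Algorithmica}, 11:116--132, 1994.

\bibitem{chazelle96}
B.~Chazelle and J.~Matou\v{s}ek.
On linear-time deterministic algorithms for optimization problems in fixed dimension.
\emph{J. Algorithms}, 21:579--597, 1996.

\bibitem{clarkson88}
K.~L. Clarkson.
A randomized algorithm for closest-point queries.
\emph{SIAM J. Comput.}, 17:830--847, 1988.

\bibitem{clarkson89}
K.~L. Clarkson and P.~W. Shor.
Applications of random sampling in computational geometry, II.
\emph{Discrete Comput. Geom.}, 4:387--421, 1989.

\bibitem{cohen93}
E.~Cohen and N.~Megiddo.
Maximizing concave functions in fixed dimension.
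In \emph{Complexity in Numerical Optimization}. World Scientific, 1993.

\bibitem{deloera10}
J.~A. De~Loera, J.~Rambau, and F.~Santos.
\emph{Triangulations: Structures for Algorithms and Applications}.
Springer, 2010.

\bibitem{dobkin90}
D.~P. Dobkin and D.~G. Kirkpatrick.
Determining the separation of preprocessed polyhedra: A unified approach.
In \emph{Proc. 17th ICALP}, pages 400--413, 1990.

\bibitem{edelsbrunner90}
H.~Edelsbrunner and E.~P. M\"ucke.
Simulation of simplicity: A technique to cope with degenerate cases in geometric algorithms.
\emph{ACM Trans. Graph.}, 9:66--104, 1990.

\bibitem{edelsbrunner91}
H.~Edelsbrunner and W.~Shi.
An $O(n\log^2h)$ time algorithm for the three-dimensional convex hull problem.
\emph{SIAM J. Comput.}, 20:259--269, 1991.

\bibitem{kirkpatrick86}
D.~G. Kirkpatrick and R.~Seidel.
The ultimate planar convex hull algorithm?
\emph{SIAM J. Comput.}, 15:287--299, 1986.

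\bibitem{matousek93linear}
J.~Matou\v{s}ek.
Linear optimization queries.
\emph{J. Algorithms}, 14:432--448, 1993.

\bibitem{matousek95}
J.~Matou\v{s}ek.
Approximations and optimal geometric divide-and-conquer.
\emph{J. Comput. System Sci.}, 50:203--208, 1995.

\bibitem{matousek93ray}
J.~Matou\v{s}ek and O.~Schwarzkopf.
On ray shooting in convex polytopes.
\emph{Discrete Comput. Geom.}, 10:215--232, 1993.

\bibitem{megiddo79}
N.~Megiddo.
Combinatorial optimization with rational objective functions.
\emph{Math. Oper. Res.}, 4:414--424, 1979.

\bibitem{megiddo84}
N.~Megiddo.
Linear programming in linear time when the dimension is fixed.
\emph{J. ACM}, 31:114--127, 1984.

\bibitem{miller14}
G.~L. Miller and D.~R. Sheehy.
A new approach to output-sensitive Voronoi diagrams and Delaunay triangulations.
arXiv:1212.5098, 2012.

\bibitem{mitchell01}
J.~S.~B. Mitchell and J.~O'Rourke.
Computational geometry column 42.
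\emph{Internat. J. Comput. Geom. Appl.}, 11:573--582, 2001.

\bibitem{norton92}
C.~H. Norton, S.~A. Plotkin, and \'E.~Tardos.
Using separation algorithms in fixed dimension.
\emph{J. Algorithms}, 13:79--98, 1992.

\bibitem{preparata92}
F.~P. Preparata and R.~Tamassia.
Efficient point location in a convex spatial cell-complex.
\emph{SIAM J. Comput.}, 21:267--280, 1992.

\bibitem{seidel86}
R.~Seidel.
Constructing higher-dimensional convex hulls at logarithmic cost per face.
In \emph{Proc. 18th ACM Symposium on Theory of Computing}, pages 404--413, 1986.

\bibitem{swart85}
G.~Swart.
Finding the convex hull facet by facet.
\emph{J. Algorithms}, 6:17--48, 1985.

\end{thebibliography}

\end{document}
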